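\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\def\IR{\mathbb{R}}
\def\IC{\mathbb{C}}
\def\IZ{\mathbb{Z}}
\def\CC{\mathcal{C}}
\def\Lie{\mathcal{L}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{Steady Ricci solitons with Euclidean volume growth and rapidly decaying scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chan, Chow, Ma, and Zhang proved a quadratic decay lower bound for the scalar curvature of $4$-dimensional non-Ricci-flat steady soliton singularity models, and proposed an inverse linear lower bound for steady solitons with no sign condition on the curvature. We show that both bounds fail for noncollapsed steady solitons in high dimensions. For every $n\ge 35$ we construct a complete, noncollapsed, non-Ricci-flat steady gradient Ricci soliton with bounded curvature whose scalar curvature decays, in some directions, faster than the distance to the power $14-n$. These solitons have Euclidean volume growth, and their tangent flows at infinity are Ricci-flat cones. We also show that, in any dimension, the quadratic bound can fail only in the presence of such a tangent flow.
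\end{abstract}

\section{Introduction and background}

Steady solitons are the basic models for Type II singularities of the Ricci flow. Bamler's theory \cite{Bam20a,Bam20b,Bam20c} assigns to a noncollapsed steady soliton its tangent flows at infinity. These are possibly singular shrinking solitons, and each of them either has positive scalar curvature or is a Ricci-flat cone. The first alternative occurs for the Bryant soliton and for the noncollapsed solitons of Appleton \cite{App17} and Lai \cite{Lai20}. For recent rigidity theorems in that case, see Chan and Lai \cite{CL26} and Fang \cite{Fan26}. This paper concerns the second alternative.

Can a steady soliton that is not Ricci flat look like a Ricci-flat cone at large scales? Several results point to a negative answer. Perelman \cite[11.4]{Per02} proved that a nonflat ancient solution with bounded nonnegative curvature operator has zero asymptotic volume ratio. Ma and Zhang \cite{MZ21} proved the same for noncollapsed steady solitons with $\Ric\ge0$, under an additional curvature condition. In dimension $4$, Bamler, Chow, Deng, Ma, and Zhang \cite{BCDMZ21} showed, with no sign assumption, that a steady soliton singularity model with a conical tangent flow at infinity is Ricci flat.

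In higher dimensions the conical alternative has remained unresolved. It is one of the two cases in the dichotomy of Deng, Wang, and Zhang \cite{DWZ26} for ancient flows with $\Ric\ge0$. Bamler, Chan, Ma, and Zhang \cite{BCMZ21} proved that the order of volume growth of a noncollapsed non-Ricci-flat steady soliton with bounded curvature lies between $\frac{n+1}{2}$ and $n$. To our knowledge, all previously known steady gradient solitons of order $n$ are Ricci flat.

The question is closely tied to lower bounds for the scalar curvature. Chan, Chow, Ma, and Zhang \cite{CCMZ22} used \cite{BCDMZ21} to prove that
\begin{equation}\label{eq:quadratic}
R(x)\ge \frac{c}{1+|xo|^2}
\end{equation}
on every $4$-dimensional noncollapsed non-Ricci-flat steady soliton with bounded curvature. Here $o$ is a fixed point and $|xo|$ denotes distance. They suggested the conjecture that
\begin{equation}\label{eq:linear}
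R(x)\ge \frac{c}{1+|xo|}
\end{equation}
holds on steady solitons without any nonnegativity assumption on the curvature. In view of the cigar, we read this as a statement about noncollapsed non-Ricci-flat solitons. We shall show that the conical alternative does occur, and that \eqref{eq:quadratic} and \eqref{eq:linear} are both false in high dimensions.

Our conventions are those of \cite{CCMZ22}. A steady gradient Ricci soliton $(M^n,g,f)$ satisfies $\Ric=\nabla^2f$, and hence
\begin{equation}\label{eq:R}
\Delta R+\langle\nabla f,\nabla R\rangle=-2|{\Ric}|^2 .
\end{equation}
Its canonical form is the Ricci flow obtained by pulling back $g$ by the flow of $-\nabla f$. The soliton is \emph{noncollapsed} if the pointed Nash entropy of its canonical form satisfies
\begin{equation}\tag{NELB}\label{eq:NELB}
\inf_{\tau>0}\mathcal N_{o,0}(\tau)>-\infty .
\end{equation}

\section{Statements of the results}

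Our main result is the following existence theorem.

\begin{Theorem}\label{thm:main}
Let $k\ge 8$ be an integer, and set $m=2k+1$, $n=2m+1$, and $\beta=\frac{km}{k+2}$. Let
\[
X=\{z\in\IC^{m+1}: z_0^k+\dots+z_m^k=1\}.
\]
Then $M^n=\IR\times X$ carries a complete noncollapsed steady gradient Ricci soliton $(g,f)$ with $R>0$ and with the following properties.
\begin{enumerate}[(a)]
\item The Euclidean Sobolev inequality holds, and $C^{-1}S^n\le |B_S(o)|\le CS^n$ for all $S>0$. The Gromov--Hausdorff tangent cone at infinity is the product of $\IR$ with the Calabi--Yau cone $\{z_0^k+\dots+z_m^k=0\}$.
\item Writing $d=1+|xo|$, we have on all of $M$
\[
|{\Rm}|\le C d^{-2/\beta},\qquad |{\Ric}|\le Cd^{-1},\qquad R\le Cd^{-2+2/\beta}.
\]
In particular, $R(x)\,|xo|\to0$ as $x\to\infty$.
\item On the hypersurface $\{0\}\times X$ we have $R\le Cd^{-(2\beta-2)}$, where $2\beta-2>n-11$.
\end{enumerate}
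\end{Theorem}

Thus \eqref{eq:linear} fails along every divergent sequence of points. Taking products, we see that no polynomial lower bound holds with an exponent independent of the dimension.

\begin{Corollary}\label{cor:all}
For every $n\ge35$ there is a complete, noncollapsed, non-Ricci-flat steady gradient Ricci soliton of dimension $n$, with bounded curvature and Euclidean volume growth, such that
\[
\liminf_{x\to\infty}R(x)\,|xo|^{n-14}=0 .
\]
\end{Corollary}

The general estimate \cite[Theorem 2.1]{CCMZ22} implies \eqref{eq:quadratic} on steady solitons with bounded curvature. Its hypothesis on the scalar curvature near $H_n$-centers therefore cannot be dropped.

The next statement says that Ricci-flat cones are the only obstruction to \eqref{eq:quadratic}. It is a short consequence of Bamler's theory. In contrast to \cite[Corollary 2.2]{CCMZ22}, the tangent flows may be singular.

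\begin{Proposition}\label{prop:dichotomy}
Let $(M^n,g_t)_{t\le0}$ be a complete ancient Ricci flow with bounded curvature on compact time intervals that satisfies \eqref{eq:NELB}. Suppose that, at time $0$, we have $|x_io|\to\infty$ and $R(x_i)|x_io|^2\to0$. Then every tangent flow at infinity along the scales $|x_io|$ is a Ricci-flat cone. In particular, if no tangent flow at infinity is a Ricci-flat cone, then \eqref{eq:quadratic} holds at time $0$.
\end{Proposition}

\begin{Corollary}\label{cor:cone}
Every tangent flow at infinity of the solitons in Theorem \ref{thm:main} is a Ricci-flat cone.
\end{Corollary}

The dimension $35$ comes from the method, and we do not expect it to be optimal. Our solitons satisfy the entropy bound that all singularity models satisfy, but we do not prove that they are blow-up limits of flows on closed manifolds.

Here is the idea of the construction. Each smoothing $\{\sum z_j^k=a\}$, $a\ne0$, has a Calabi--Yau metric. It differs from the cone by a term that is linear in $a$ and decays at the rate $\beta$. Over $s\in\IR$ we place the smoothing with
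\[
a=1+i\eps s .
\]
This line misses the origin, so all the fibers are smooth. Since $a$ is affine in $s$, a single correction term produces an approximate soliton with potential $s$ and with a square integrable error. A cyclic symmetry gives enough control of the Lichnerowicz Laplacian to carry this out, although the metric on the cone is not explicit.

Several ideas are borrowed. Fibering a space by the smoothings of a cone is the method by which Li \cite{Li19}, Conlon and Rochon \cite{CR21}, and Sz\'ekelyhidi \cite{Sze19} built Calabi--Yau metrics with singular tangent cones. Stolarski \cite{Sto19} used modes of a Ricci-flat cone to construct finite-time singularities, and Brendle and Kapouleas \cite{BK17} obtained an ancient flow by slowly varying Eguchi--Hanson metrics. An analogue in mean curvature flow is the construction, announced by Daskalopoulos, D\'avila, del Pino, and Wei, of nonconvex entire translators from the Bombieri--De Giorgi--Giusti graph. The nonnegativity of the Lichnerowicz Laplacian of a Calabi--Yau metric is well known (see \cite{DWW05}). The use of its strict positivity follows the work of Deruelle and Kr\"oncke \cite{DK21} on ALE spaces.

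\section{Proofs of the results}

Let $k,m,n,\beta$ be as in Theorem \ref{thm:main}, and let $w=\beta/k=\frac{m}{m+1-k}\in(1,2)$. Since $\beta=m-4+\frac6{k+2}$ and $k\ge8$, we have
\begin{equation}\label{eq:window}
\tfrac{2m}3+2<\beta<m-3 .
\end{equation}
We may therefore fix a number $\nu$ with
\begin{equation}\label{eq:nu}
m+1<\nu<2m-2-\beta<2\beta-2 .
\end{equation}
For a $2$-tensor $T$, not necessarily symmetric, we write
\[
LT=\Delta T+2\Rm(T),\qquad \Rm(T)_{ij}=R_{ikjl}T_{kl}.
\]
For a Ricci-flat metric, $-L$ is the Lichnerowicz Laplacian. Lie derivatives are denoted by $\Lie$. The group $\IZ_k$ acts on $\IC^{m+1}$ by scalar multiplication, and \emph{invariant} means invariant under this action unless another group is named.

\subsection{The Calabi--Yau fiber}

Let $P=\sum z_j^k$ and $\CC=\{P=0\}\setminus\{0\}$. The fibers of $P$ carry the holomorphic volume forms $\Omega=dz_0\wedge\dots\wedge dz_m/dP$. The fiber $X$ is homotopy equivalent to a wedge of $(k-1)^{m+1}$ spheres of dimension $m$ \cite{Mil68}.

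Fano Fermat hypersurfaces are K\"ahler--Einstein \cite{Tia00,AGP06}. The Calabi ansatz (see \cite[\S1.3]{CH13}) therefore makes $\CC$ a Ricci-flat K\"ahler cone. Its K\"ahler form is $\frac i2\partial\bar\partial\sigma^2$, where the radius satisfies $\sigma(tz)=|t|^{1/w}\sigma(z)$ for $t\in\IC^*$, and its volume form is a constant multiple of $\Omega\wedge\bar\Omega$.

On $X$ and $\CC$, the notation $T=O(\rho^a)$, for a radius function $\rho$, means that $|\nabla^jT|\le C_j\rho^{a-j}$ for all $j\ge 0$. We use the following facts from Conlon and Hein \cite[Theorem 2.1 and \S\S2.2--2.3]{CH13}. Consider an asymptotically conical K\"ahler manifold of complex dimension $m$ with K\"ahler form $\omega$. It satisfies the Euclidean Sobolev inequality. If $F=O(\rho^{a-2})$ with $2-2m<a<0$, then each of the equations
\begin{equation}\label{eq:CH}
\Delta u=F,\qquad\qquad (\omega+\tfrac i2\partial\bar\partial u)^m=e^F\omega^m
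\end{equation}
has a unique solution $u=O(\rho^a)$.

\begin{Lemma}\label{lem:fiber}
There is an invariant function $b$ on $X$ such that $\frac i2\partial\bar\partial b$ is the K\"ahler form of a complete Ricci-flat metric $g_X$. Under an equivariant identification of the ends,
\[
g_X=g_\CC+O(\sigma^{-\beta}),\qquad b=\sigma^2+O(\sigma^{2-\beta}).
\]
For $\zeta\in\IC$ and a $2$-tensor $T$, define
\[
Y=\tfrac12\nabla b,\quad Y_\zeta=(\re\zeta)Y+(\im\zeta)JY,\quad D_\zeta T=2(\re\zeta)T-\Lie_{Y_\zeta}T,\quad H_\zeta=D_\zeta g_X .
\]
Then
\begin{equation}\label{eq:DH}
H_\zeta=O(\sigma^{-\beta}),\qquad D_\zeta H_\eta=\beta H_{\zeta\eta}+O(\sigma^{-2\beta}).
\end{equation}
\end{Lemma}

\begin{proof}
Extend $\sigma^2$ to a smooth positive function $U$ on a $\IC^*$-invariant neighborhood of $\CC$ in $\IC^{m+1}\setminus\{0\}$, with $U(tz)=|t|^{2/w}U(z)$. Every such neighborhood contains the end of $X$, and we shrink it as needed. Then $\frac i2\partial\bar\partial U$ defines a metric $\gamma$ on each fiber of $P$.

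Let $\Lambda$ be the $(1,0)$ vector field with $\Lambda P=1$ that is $\partial\bar\partial U$-orthogonal to the fibers. The field $P\Lambda$ is $\IC^*$-invariant. We identify the ends of $\CC$ and $X$ by the time-one flow of $\Lambda+\bar\Lambda$. A dilation carries the part of $X$ where $U\approx S^2$ to the part of $\{P=S^{-\beta}\}$ where $U\approx1$. Hence a smooth homogeneous fiberwise tensor whose norm has degree $j$ is $O(\sigma^j)$ on $X$, and it differs from its restriction to $\CC$ by $O(\sigma^{j-\beta})$.

We first improve $U$. Let $F$ be the logarithm of the ratio of the volume form of $\gamma$ to $\Omega\wedge\bar\Omega$, normalized to vanish on $\CC$. This function is $\IC^*$-invariant, and Taylor's formula gives
\[
F=\re(PF_1)+O(|P|^2U^{-\beta}),\qquad F_1=2\Lambda F .
\]
Since $2-2m<2-\beta<0$, the equation $\frac14\Delta_\CC v=-F_1$ has a unique solution that is homogeneous of degree $2-\beta$. By uniqueness, $v$ transforms under the circle action as $F_1$ does. Extend $v$ off $\CC$ with the same transformation law under $\IC^*$, and replace $U$ by $U+\re(Pv)$. As $P$ is constant on the fibers, this removes the linear term of $F$. From now on $\gamma$, $\Lambda$, and $F$ refer to the new $U$, so that $F=O(\sigma^{-2\beta})$ on $X$.

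A regularized maximum of $U$ and $\log(1+|z|^2)+C$, with $C$ large, defines an invariant strictly plurisubharmonic function on $X$ that equals $U$ near infinity. Solving the second equation in \eqref{eq:CH}, we obtain the invariant potential $b$, with
\[
b=U+O(\sigma^{2-2\beta}),\qquad g_X=\gamma+O(\sigma^{-2\beta}).
\]

To prove \eqref{eq:DH}, let $Z=w\sum z_j\partial_{z_j}$, and put $Z_\zeta=\zeta Z+\bar\zeta\bar Z$ and $\Lambda_\zeta=\zeta\Lambda+\bar\zeta\bar\Lambda$. The flows of these fields map fibers to fibers, so their Lie derivatives act on fiberwise tensors. We have
\[
ZU=U,\qquad ZP=\beta P,\qquad \Lie_{Z_\zeta}\gamma=2(\re\zeta)\gamma,\qquad [Z_\zeta,\Lambda_\eta]=-\beta\Lambda_{\zeta\eta}.
\]
The first identity gives $\iota_Z\partial\bar\partial U=\bar\partial U$. Thus the vertical field $Z-\beta P\Lambda$ is the $(1,0)$ part of $\frac12\nabla^\gamma U$. Consequently, along $X$,
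\[
Y_\zeta=Z_\zeta-\beta\Lambda_\zeta+O(\sigma^{1-2\beta}).
\]
The operator $\Lie_{\Lambda_\zeta}$ lowers the degree by $\beta$. Therefore $H_\eta=\beta\Lie_{\Lambda_\eta}\gamma+O(\sigma^{-2\beta})$, and, up to terms that are $O(\sigma^{-2\beta})$,
\[
D_\zeta H_\eta=\beta\,(2\re\zeta-\Lie_{Z_\zeta})\Lie_{\Lambda_\eta}\gamma
=-\beta\Lie_{[Z_\zeta,\Lambda_\eta]}\gamma=\beta^2\Lie_{\Lambda_{\zeta\eta}}\gamma=\beta H_{\zeta\eta}.\qedhere
\]
\end{proof}

We have $\Delta b=4m$ and $|\nabla b|^2=4b+O(\sigma^{2-\beta})$. Fix a constant $B$ so large that
\[
\rho:=\sqrt{b+B}\quad\text{satisfies}\quad \rho\ge1,\quad|\nabla\rho|\le1 .
\]
Then $\Delta\log\rho\ge2(m-1)\rho^{-2}$, which gives the Hardy inequality $\|u/\rho\|_2\le C\|\nabla u\|_2$ for compactly supported $u$.

The tensor $H_1=2g_X-\nabla^2b$ is anti-Hermitian, and $H_i=JH_1$ as endomorphisms. Hence $H_\zeta$ is trace-free and $|H_\zeta|=|\zeta||H_1|$. Since $\Delta b$ is constant and $\Ric=0$, the tensor $H_\zeta$ is also divergence-free. It is a variation of $g_X$ by scalings and diffeomorphisms, so $LH_\zeta=0$. Finally, $H_1\not\equiv0$, for otherwise $\nabla^2b=2g_X$ and $X$ would be contractible.

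\subsection{The Lichnerowicz Laplacian of the fiber}

On a Calabi--Yau manifold, a $2$-tensor splits into a $2$-form, a symmetric Hermitian part, and a symmetric anti-Hermitian part. The Hermitian part corresponds to a $(1,1)$-form. The anti-Hermitian part corresponds to a $(0,1)$-form $\varphi$ with values in $T^{1,0}$, and thus to the $(m-1,1)$-form $\varphi\lrcorner\,\Omega$. These maps are parallel and isometric up to constant factors, so they carry $-L$ to the Hodge Laplacian. On each summand, $-\int\langle LT,T\rangle$ thus becomes
\[
Q(\alpha)=\|d\alpha\|_2^2+\|d^*\alpha\|_2^2 .
\]
The next lemma is where the cyclic symmetry is used.

\begin{Lemma}\label{lem:cone}
Every compactly supported invariant $2$-tensor $T$ on $\CC$ satisfies
\[
-\int_\CC\langle LT,T\rangle\ge(m-1-\beta)^2\int_\CC\frac{|T|^2}{\sigma^2}.
\]
\end{Lemma}

\begin{proof}
Let $\alpha$ be a compactly supported complex form, and let $e$ be one of the unit fields $\partial_\sigma$, $J\partial_\sigma$. By Cartan's formula and integration by parts,
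\begin{equation}\label{eq:cartan}
\int\frac{\langle\Lie_{\sigma e}\alpha,\alpha\rangle}{\sigma^2}
=\int\frac{\langle\iota_e\alpha,d^*\alpha\rangle+\langle d\alpha,e^\flat\wedge\alpha\rangle}{\sigma}
+2\int\frac{\langle\iota_e\alpha,\iota_{\partial_\sigma}\alpha\rangle}{\sigma^2}.
\end{equation}
Since $|\iota_e\alpha|^2+|e^\flat\wedge\alpha|^2=|\alpha|^2$, the first integral on the right is at most $\|\alpha/\sigma\|_2\,Q(\alpha)^{1/2}$ in absolute value.

For a $2$-form, take $e=\partial_\sigma$. The real part of the left side is $-(m-3)\|\alpha/\sigma\|_2^2$, and the last term is nonnegative. So $Q(\alpha)\ge(m-3)^2\|\alpha/\sigma\|_2^2$, which suffices for the first two summands.

For $\alpha=\varphi\lrcorner\,\Omega$, take $e=J\partial_\sigma$. The Reeb field $\xi=\sigma e$ generates the circle action $z\mapsto e^{iw\theta}z$, and $\Lie_\xi\Omega=im\Omega$. The group $\IZ_k$ is generated by the time $2\pi/\beta$ map of this action. Hence $\alpha$ is an orthogonal sum of Fourier modes with
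\[
\Lie_\xi\alpha=iq\alpha,\qquad q\in m+\beta\IZ ,
\]
and it suffices to treat one mode. By \eqref{eq:window}, $|q|\ge m-\beta$. Write $\alpha=\alpha_0+e^\flat\wedge\alpha_1+d\sigma\wedge\alpha_2+e^\flat\wedge d\sigma\wedge\alpha_3$, where the $\alpha_j$ involve neither $e^\flat$ nor $d\sigma$. Then
\[
2|\langle\iota_e\alpha,\iota_{\partial_\sigma}\alpha\rangle|=2|\langle\alpha_1,\alpha_2\rangle|\le|\alpha|^2 .
\]
So \eqref{eq:cartan} gives $(|q|-1)\|\alpha/\sigma\|_2\le Q(\alpha)^{1/2}$.
\end{proof}

Let $\dot H^1$ denote the completion of the compactly supported invariant $2$-tensors in the norm $\|\nabla T\|_2$.

\begin{Lemma}\label{lem:coercive}
There is $c>0$ such that every $T\in\dot H^1(X)$ satisfies
\begin{equation}\label{eq:coerciveX}
\int_X|\nabla T|^2-2\langle\Rm(T),T\rangle\ge c\int_X|\nabla T|^2 .
\end{equation}
Moreover, for each invariant $F=O(\rho^{-\nu-2})$ there is a unique invariant $T=O(\rho^{-\nu})$ with $LT=F$.
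\end{Lemma}

\begin{proof}
On the cone, $L=\partial_\sigma^2+\frac{2m-1}\sigma\partial_\sigma-\sigma^{-2}\mathcal A$, where $\mathcal A$ is a self-adjoint elliptic operator on the link. The rates of the homogeneous solutions of $LT=0$ are $1-m\pm\sqrt{(m-1)^2+\mu}$, where $\mu$ runs over the eigenvalues of $\mathcal A$. Lemma \ref{lem:cone} says that $(m-1)^2+\mu\ge(m-1-\beta)^2$ for invariant tensors. So no invariant homogeneous solution has its rate in the interval $(\beta+2-2m,-\beta)$, and this interval contains $[-\nu,1-m]$. It follows that
\begin{equation}\label{eq:improve}
T\in\dot H^1(X),\quad LT=O(\rho^{-\nu-2})\quad\Longrightarrow\quad T=O(\rho^{-\nu}).
\end{equation}
Indeed, $T/\rho\in L^2$ and scaled interior estimates give $T=O(\rho^{1-m})$. The weight can then be moved across an interval that is free of homogeneous rates, by the theory of Lockhart and McOwen \cite{LM85} applied to invariant tensors.

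\medskip\noindent\textbf{Claim.} \emph{If $T\in\dot H^1(X)$ and the associated forms are closed and coclosed, then $T=0$.}\medskip

By \eqref{eq:improve}, $T=O(\rho^{-\nu})$, so $T\in L^2$. On an asymptotically conical manifold, the $L^2$ harmonic forms of degree less than half the dimension are isomorphic to the compactly supported cohomology \cite[Theorem 1A]{HHM04}. As $H^2_c(X)\cong H_{2m-2}(X)=0$, only the anti-Hermitian part remains. It satisfies $\bar\partial\varphi=0$, $\bar\partial^*\varphi=0$, and in particular $\varphi=O(\rho^{1-m})$.

The $(0,1)$-forms $\theta_j=dz_j(\varphi)$ are $\bar\partial$-closed and are $O(\rho^{w-m})$. By \eqref{eq:CH} we can solve $\bar\partial^*\bar\partial u_j=\bar\partial^*\theta_j$ with $u_j=O(\rho^{w+1-m})$. Then $\theta_j-\bar\partial u_j$ is a decaying harmonic $1$-form, so it vanishes by the Bochner formula and the maximum principle.

Since $\varphi$ takes values in the tangent bundle of $X$, we have $\sum z_j^{k-1}\theta_j=0$. So $\sum z_j^{k-1}u_j$ is holomorphic. It is $O(\rho^{\beta+1-m})$, and hence it is zero. Thus $u=\sum u_j\partial_{z_j}$ is tangent to $X$, with $\bar\partial u=\varphi$ and $u=O(\rho^{2-m})$. As $\Ric=0$, the equation $\bar\partial^*\bar\partial u=0$ says that $\nabla^*\nabla u=0$. The maximum principle gives $u=0$, which proves the claim.

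\medskip
Let $q(T)\ge0$ denote the left side of \eqref{eq:coerciveX}. By Lemma \ref{lem:cone} and the bound $|{\Rm}|\le C\sigma^{-2}$, inequality \eqref{eq:coerciveX} holds on $\CC$. It therefore holds for tensors supported sufficiently far out on $X$.

Suppose that $\|\nabla T_i\|_2=1$ and $q(T_i)\to0$. By the claim, $T_i\to0$ weakly, and hence in $L^2_{\rm loc}$. Let $\chi$ be an invariant cutoff function that is supported far out and equals $1$ near infinity. Then $q(\chi T_i)\to0$, so $\|\nabla(\chi T_i)\|_2\to0$. By the Hardy inequality, $\|T_i/\rho\|_2\to0$. This contradicts $1\le q(T_i)+C\|T_i/\rho\|_2^2$, and \eqref{eq:coerciveX} follows.

The last assertion follows from the Lax--Milgram theorem and \eqref{eq:improve}, because $\rho F\in L^2$.
\end{proof}

We can now produce the correction term.

\begin{Lemma}\label{lem:K}
There are invariant, symmetric, trace-free, and divergence-free tensors $K_\eta=O(\rho^{2-\beta})$, depending $\IR$-linearly on $\eta\in\IC$, such that $LK_\eta=H_\eta$ and
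\[
G(\zeta,\eta):=D_\zeta K_\eta-K_{(\beta\zeta-2\re\zeta)\eta}=O(\rho^{-\nu}).
\]
\end{Lemma}

\begin{proof}
Since $\nabla Y=\mathrm{id}+O(\rho^{-\beta})$, equation \eqref{eq:DH} with $\zeta=1$ says that $\nabla_YH_\eta=-\beta H_\eta+O(\rho^{-2\beta})$. Hence
\[
L(bH_\eta)=4mH_\eta+4\nabla_YH_\eta=4(m-\beta)H_\eta+O(\rho^{-2\beta}).
\]
By \eqref{eq:nu} and Lemma \ref{lem:coercive}, the equation $LK_\eta=H_\eta$ has a unique invariant solution of the form
\[
K_\eta=\frac{bH_\eta}{4(m-\beta)}+O(\rho^{-\nu}).
\]
Its trace and its divergence are harmonic and decay, so they vanish. Finally, $Y_\zeta b=2(\re\zeta)b+O(\rho^{2-\beta})$. Thus \eqref{eq:DH} gives $D_\zeta(bH_\eta)=bH_{(\beta\zeta-2\re\zeta)\eta}+O(\rho^{2-2\beta})$.
\end{proof}

\subsection{An approximate soliton}

Let $\eps>0$ be small. Until we fix $\eps$, all constants are independent of it. For $s\in\IR$, set
\[
a=1+i\eps s,\qquad\lambda=|a|^{1/\beta}\ge1,\qquad\zeta=\frac{a'}{\beta a}.
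\]
Then
\begin{equation}\label{eq:ode}
|\zeta|=\frac{\eps}{\beta}\lambda^{-\beta},\qquad\lambda'=(\re\zeta)\lambda,\qquad\zeta'=-\beta\zeta^2,\qquad(\lambda^2\zeta)'=-(\beta\zeta-2\re\zeta)\lambda^2\zeta .
\end{equation}
Let $\Psi_s$ be the flow of the $s$-dependent field $-Y_{\zeta(s)}$, with $\Psi_0=\mathrm{id}$. It exists for all $s$ because $Y$ grows linearly. For any family $T_s$ of $2$-tensors,
\begin{equation}\label{eq:ds}
\partial_s(\lambda^2\Psi_s^*T_s)=\lambda^2\Psi_s^*(\partial_sT_s+D_\zeta T_s).
\end{equation}
On $M=\IR\times X$ we define
\[
\hat g_s=\lambda^2\Psi_s^*g_X,\qquad g_s=\lambda^2\Psi_s^*(g_X-K_{\lambda^2\zeta}),\qquad\bar g=ds^2+g_s,\qquad r=\lambda\,\rho\circ\Psi_s .
\]
The function $r\ge1$ is proper on $M$. The $j$-th slice derivatives of $g_s-\hat g_s$ are bounded by $C_j\eps r^{2-\beta-j}$, so $\bar g$ is a metric. Let
\[
A=\nabla^2_{\bar g}s=\tfrac12\partial_sg_s,\qquad E=\Ric_{\bar g}-A .
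\]
Unless stated otherwise, norms and derivatives on $M$ refer to $\bar g$.

\begin{Lemma}\label{lem:error}
The metric $\bar g$ is complete. For all $j\ge0$,
\begin{gather}
|\nabla^jA|\le C_j\eps r^{-\beta},\qquad|\nabla^j\Rm_{\bar g}|\le C_jr^{-2},\qquad|{\Rm_{\bar g}-\Rm_{\hat g_s}}|\le C\eps r^{-2},\label{eq:geom}\\
|\nabla r|\le C,\qquad|\partial_sr|+|\nabla\partial_sr|\le C\eps r^{-1},\label{eq:r}\\
|\nabla^jE|\le C_j\eps^2r^{-m-1},\qquad\|r\nabla^jE\|_2\le C_j\eps^{3/2}.\label{eq:E}
\end{gather}
\end{Lemma}

\begin{proof}
By \eqref{eq:ode}, \eqref{eq:ds}, and Lemma \ref{lem:K},
\begin{align}
2A&=\lambda^2\Psi_s^*\big(H_\zeta-G(\zeta,\lambda^2\zeta)\big),\label{eq:A}\\
2\partial_sA&=\lambda^2\Psi_s^*\big(D_\zeta H_\zeta-\beta H_{\zeta^2}-(\partial_s+D_\zeta)G(\zeta,\lambda^2\zeta)\big).\label{eq:dA}
\end{align}
Every quantity in this proof is the pullback by $\Psi_s$ of an expression in $\lambda,\zeta,\bar\zeta$ and finitely many fixed tensors on $X$. A slice derivative improves the bound for such an expression by a factor $r^{-1}$. An $s$-derivative multiplies the bound by at most $C|\zeta|\le C\eps$, by \eqref{eq:ode} and because $Y=O(\rho)$. So it suffices to estimate the undifferentiated quantities.

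Equation \eqref{eq:A} gives $|A|\le C\eps r^{-\beta}$. In particular, the complete metrics $g_s$ are uniformly equivalent for bounded $s$, so $\bar g$ is complete. The Gauss, Codazzi, and Riccati equations give the rest of \eqref{eq:geom}. For \eqref{eq:r}, note that
\[
\partial_s(r^2)=\lambda^2(\re\zeta)\big(2\rho^2-\tfrac12|\nabla b|^2\big)\circ\Psi_s ,
\]
where $\lambda^2|\zeta|\le\eps$ and $2\rho^2-\frac12|\nabla b|^2=O(1)$.

We next show that $|E|\le Ce$, where
\[
e=\eps^2\lambda^{2-2\beta}(\rho\circ\Psi_s)^{-\nu}=\beta^2\lambda^2|\zeta|^2(\rho\circ\Psi_s)^{-\nu}.
\]
The tangential, mixed, and normal components of $E$ are
\[
(\Ric_{g_s}-A)-\partial_sA+2A^2-(\tr A)A,\qquad\Div A-d\tr A,\qquad-\tr\partial_sA+|A|^2,
\]
where all operations refer to $g_s$. As $K_\eta$ is trace-free and divergence-free with $LK_\eta=H_\eta$,
\[
\Ric(g_X-K_{\lambda^2\zeta})=\tfrac12\lambda^2H_\zeta+O(\lambda^4|\zeta|^2\rho^{2-2\beta}).
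\]
Together with \eqref{eq:A} and \eqref{eq:nu}, this gives $|{\Ric_{g_s}}-A|\le Ce$. By \eqref{eq:dA} and \eqref{eq:DH}, $|\partial_sA|\le Ce$. Also, $|A|^2\le Ce$. The leading term of $A$ is trace-free and divergence-free for $\hat g_s$, so the mixed component is bounded by $C(e+\eps^2r^{1-2\beta})\le Ce$.

Finally, $e\le\eps^2r^{-\nu}\le\eps^2r^{-m-1}$ by \eqref{eq:nu}, and
\[
\int_Mr^2e^2\le C\eps^4\int_\IR\lambda^{2m+6-4\beta}\,ds\int_X\rho^{2-2\nu}\le C\eps^3 .
\]
Here the integral over $X$ converges because $\nu>m+1$. The integral over $\IR$ equals $C/\eps$, because $4\beta-2m-6>\beta$ by \eqref{eq:window}.
\end{proof}

\begin{Lemma}\label{lem:ineq}
Let $p=\frac{2n}{n-2}$. For small $\eps$, every compactly supported tensor $T$ on $(M,\bar g)$ satisfies
\begin{equation}\label{eq:sobolev}
\|T/r\|_2+\|T\|_p\le C\|\nabla T\|_2 .
\end{equation}
If $T$ is an invariant $2$-tensor, then also
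\begin{equation}\label{eq:coerciveM}
\int_M|\nabla T|^2-2\langle\Rm(T),T\rangle\ge c\int_M|\nabla T|^2 .
\end{equation}
\end{Lemma}

\begin{proof}
By Kato's inequality it suffices to prove \eqref{eq:sobolev} for a function $u$. The Hardy and Sobolev inequalities of $X$ are scale invariant, so they hold uniformly on the slices $X_s=(X,g_s)$. Integrating the former in $s$ bounds $\|u/r\|_2$. Next, put $N=n-1$. We differentiate in $s$ and use $|{\tr A}|\le C/r$ to get
\[
\sup_s\int_{X_s}|u|^{\frac{2N}{n-2}}\le C\int_M|u|^{p/2}\Big(|\nabla u|+\frac{|u|}r\Big)\le C\|u\|_p^{p/2}\|\nabla u\|_2 .
\]
H\"older's inequality and the Sobolev inequality on the slices then give
\[
\|u\|_p^p\le\int_\IR\Big(\int_{X_s}|u|^{\frac{2N}{N-2}}\Big)^{\frac{N-2}N}\Big(\int_{X_s}|u|^{\frac{2N}{n-2}}\Big)^{\frac2N}ds
\le C\|\nabla u\|_2^{2+2/N}\|u\|_p^{p/N}.
\]
This proves \eqref{eq:sobolev}.

Along a slice, a $2$-tensor $T$ consists of its tangential part $T^\top$, two $1$-forms, and a function. Let $\hat\nabla T$ be the collection of their $\hat g_s$-derivatives along the slice. By \eqref{eq:geom}, the integrand on the left of \eqref{eq:coerciveM} is at least
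\[
|\nabla_{\partial_s}T|^2+|\hat\nabla T|_{\hat g_s}^2-2\langle\Rm_{\hat g_s}(T^\top),T^\top\rangle_{\hat g_s}-C\eps\big(|\hat\nabla T|^2+r^{-2}|T|^2\big).
\]
The volume forms of $g_s$ and $\hat g_s$ have ratio $1+O(\eps)$. We apply \eqref{eq:coerciveX} to $T^\top$ on each slice and absorb the errors by the Hardy inequality.
\end{proof}

The Sobolev inequality implies $|B_S(x)|\ge cS^n$ for all $x$ and $S$. Together with \eqref{eq:geom}, this shows that $\bar g$ has bounded geometry, uniformly in $\eps$.

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1: Solving the soliton equation.}
We look for $g=\bar g+h$, with $h$ invariant and symmetric, such that
\begin{equation}\label{eq:soliton}
2\Ric_g=\Lie_Vg,\qquad V=\partial_s+W,\qquad W^l=g^{ij}\big(\Gamma(g)^l_{ij}-\Gamma(\bar g)^l_{ij}\big).
\end{equation}
We have $\Lie_{\partial_s}g=2A+\nabla_{\partial_s}h+Ah+hA$. By the standard formula for the Ricci--DeTurck operator \cite[Lemma 2.1]{Shi89}, equation \eqref{eq:soliton} is therefore equivalent to
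\begin{equation}\label{eq:h}
\mathcal Ph:=Lh+\nabla_{\partial_s}h=2E+Eh+hE-\mathcal Q(h),
\end{equation}
where
\[
\mathcal Q(h)=\nabla_i\big((g^{ij}-\bar g^{ij})\nabla_jh\big)+\nabla h*\nabla h+\Rm*\,h*h .
\]
The coefficients of the contractions $*$ are smooth functions of $h$.

Let $\dot H^{-1}$ be the dual of $\dot H^1(M)$, and let $H^j$ be the usual Sobolev spaces. We use the following spaces of invariant symmetric tensors:
\[
\mathcal X=\{h\in\dot H^1:\nabla h\in H^n\},\quad\|h\|_{\mathcal X}=\|\nabla h\|_{H^n},\qquad\mathcal Y=\dot H^{-1}\cap H^{n-1}.
\]
By \eqref{eq:sobolev} and bounded geometry, $\|h\|_{C^4}\le C\|h\|_{\mathcal X}$, and the elements of $\mathcal X$ tend to zero at infinity.

\medskip\noindent\textbf{Claim.} \emph{For each $F\in\mathcal Y$ there is a unique $h\in\mathcal X$ with $\mathcal Ph=F$, and $\|h\|_{\mathcal X}\le C\|F\|_{\mathcal Y}$.}\medskip

We have $|{\Div\partial_s}|=|{\tr A}|\le C\eps r^{-2}$. So for compactly supported $h$, Lemma \ref{lem:ineq} gives
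\begin{equation}\label{eq:P}
-\int\langle\mathcal Ph,h\rangle=\int|\nabla h|^2-2\langle\Rm(h),h\rangle+\tfrac12(\tr A)|h|^2\ge c\|\nabla h\|_2^2 .
\end{equation}
We solve the Dirichlet problem on $\{r<S\}$ by the Lax--Milgram theorem and let $S\to\infty$. A weak limit is a solution $h\in\dot H^1$ with $\|\nabla h\|_2\le C\|F\|_{\dot H^{-1}}$.

For uniqueness, suppose that $\mathcal Ph=0$, and let $\chi=\chi_0(r/S)$ be a standard cutoff function. By \eqref{eq:P} and \eqref{eq:r},
\[
c\|\nabla(\chi h)\|_2^2\le\int\big(|\nabla\chi|^2-\chi\partial_s\chi\big)|h|^2\le C\int_{\{r\ge S\}}\frac{|h|^2}{r^2}\longrightarrow0 .
\]
So $h=0$. For the higher derivatives, we differentiate $\mathcal Ph=F$ and sum the interior estimates for $\nabla h$ over a uniformly locally finite cover by unit balls. The undifferentiated tensor $h$ occurs only in the terms $\nabla^j\Rm*\,h$, whose $L^2$ norms are at most $C_j\|h/r\|_2$. This proves the claim.

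\medskip
By \eqref{eq:E} and \eqref{eq:sobolev}, we have $\|E\|_{\mathcal Y}\le C\eps^{3/2}$ and $\|Eh+hE\|_{\mathcal Y}\le C\eps^2\|h\|_{\mathcal X}$. For small $h$, \eqref{eq:sobolev} also gives
\[
\|\mathcal Q(h)\|_{\dot H^{-1}}\le C\Big(\|h\|_\infty\|\nabla h\|_2+\big\||\nabla h|^2\big\|_{\frac{2n}{n+2}}+\|h\|_\infty\|h/r\|_2\Big)\le C\|h\|_{\mathcal X}^2 ,
\]
since $\nabla h\in L^2\cap L^\infty$. The usual product estimates give the same bound in $H^{n-1}$. In the same way,
\[
\|\mathcal Q(h)-\mathcal Q(h')\|_{\mathcal Y}\le C\big(\|h\|_{\mathcal X}+\|h'\|_{\mathcal X}\big)\|h-h'\|_{\mathcal X}.
\]
The contraction mapping principle now yields a solution of \eqref{eq:h} with $\|h\|_{\mathcal X}\le C\eps^{3/2}$. It is smooth by elliptic regularity, and $g$ is complete.

\medskip\noindent\textbf{Step 2: Pointwise decay.}
We show that
\begin{equation}\label{eq:decay}
|h|+|\nabla h|+|\nabla^2h|\le C\eps^{3/2}r^{1-m}.
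\end{equation}
Let $u=|h|^2$. Pair \eqref{eq:h} with $h$, and absorb the terms of size $|h||\nabla h|^2$ into the positive gradient term. Using \eqref{eq:E}, we obtain
\begin{equation}\label{eq:sub}
\nabla_i(g^{ij}\nabla_ju)+\partial_su\ge-Cr^{-2}\big(u+\eps^4r^{2-2m}\big).
\end{equation}
We apply De Giorgi's iteration. The drift term is harmless because $|\partial_sr|\le C/r$.

Fix $S\ge2$ and $\ell\ge\eps^4S^{2-2m}$, and set
\[
\ell_j=(2-2^{-j})\ell,\quad S_j=(1-2^{-j-1})S,\quad v_j=(u-\ell_j)_+,\quad I_j=\ell^{-2}S^{-n}\int_{\{r\ge S_j\}}v_j^2 .
\]
Each $v_j$ has compact support. Let $\chi_j$ be a cutoff function of $r$ that vanishes for $r\le S_j$ and equals $1$ for $r\ge S_{j+1}$. By \eqref{eq:r} we may arrange that $|\nabla\chi_j|^2+|\partial_s\chi_j|\le C4^jS^{-2}$. The set $\Sigma_j=\{r\ge S_j,\ u>\ell_{j+1}\}$ has volume at most $4^{j+1}S^nI_j$. Testing \eqref{eq:sub} with $\chi_j^2v_{j+1}$ and integrating the drift term by parts, we get
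\[
\int|\nabla(\chi_jv_{j+1})|^2\le C4^jS^{-2}\int_{\Sigma_j}(v_{j+1}^2+\ell^2)\le C16^jS^{n-2}\ell^2I_j .
\]
The Sobolev and H\"older inequalities now give $I_{j+1}\le C^{j+1}I_j^{1+2/n}$. So if $I_0$ is less than a fixed positive constant, then $I_j\to0$, and $u\le2\ell$ on $\{r\ge S\}$.

Write $\mu(S)=\sup_{\{r\ge S\}}u$. Since $\int_{\{r\ge S/2\}}u^2\le\mu(S/2)^{2-p/2}\|h\|_p^p$, we have shown that
\[
\mu(S)\le C\eps^4S^{2-2m}+C\mu(S/2)^{1-\frac p4}\big(S^{2-n}\|h\|_p^2\big)^{\frac p4}\le4^{-m}\mu(S/2)+C\eps^3S^{2-2m}.
\]
As $\mu\le C\eps^3$, iteration gives $\mu(S)\le C\eps^3S^{2-2m}$. Schauder estimates on unit balls and \eqref{eq:E} then yield \eqref{eq:decay}.

Since $m-1>\beta$, it follows that
\begin{equation}\label{eq:curv}
|{\Rm_g}|\le Cr^{-2},\qquad|{\Ric_g}-A|\le C\eps^{3/2}r^{1-m},\qquad|{\Ric_g}|\le C\eps r^{-\beta}.
\end{equation}
It also follows that $|h|+r|\nabla h|+r^2|\nabla^2h|\le C\eps^{3/2}$, so Lemma \ref{lem:ineq} holds for $g$ as well. By \eqref{eq:A} and $H_1\not\equiv0$, we have $|A|\ge c\eps$ at some point of $\{s=0\}$. Hence \eqref{eq:curv} shows that $g$ is not Ricci flat when $\eps$ is small.

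\medskip\noindent\textbf{Step 3: The soliton is gradient.}
In this step all operations refer to $g$. Write $\nabla_iV_j=R_{ij}+\Theta_{ij}$, where $\Theta=\frac12dV^\flat$. Commuting derivatives in $\nabla^i\nabla_jV_i$ and using the contracted Bianchi identity, we find that $\nabla^i\Theta_{ij}=-\frac12\nabla_jR-R_{ij}V^i$. Equivalently,
\[
\nabla^i\Theta_{ij}+V^i\Theta_{ij}=-\tfrac12\nabla_j\big(R+|V|^2\big).
\]
Taking the exterior derivative gives $-dd^*\Theta+\Lie_V\Theta=0$. By the Weitzenb\"ock formula, this reads
\[
\Delta\Theta+\nabla_V\Theta+2\Rm(\Theta)=0 .
\]
Now $V^\flat=ds+h(\partial_s,\cdot)+g(W,\cdot)$ and $h\in\mathcal X$. So $\Theta$ is invariant and belongs to $H^2$. Since $V$ is bounded and $\Div V=R$, integration by parts gives
\[
\int|\nabla\Theta|^2-2\langle\Rm(\Theta),\Theta\rangle+\tfrac12R|\Theta|^2=0 .
\]
As $|R|\le C\eps r^{-2}$, Lemma \ref{lem:ineq} forces $\Theta=0$. The manifold $M$ is simply connected. Hence $V=\nabla f$ for some function $f$, and $\Ric=\nabla^2f$.

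\medskip\noindent\textbf{Step 4: The scalar curvature.}
By \eqref{eq:curv}, $R\to0$ at infinity. Since $g$ is not Ricci flat, \eqref{eq:R} and the strong maximum principle give $R>0$. On $X$ we have
\[
\Delta\rho^{2-2\beta}=-4(\beta-1)\big(m-\beta|\nabla\rho|^2\big)\rho^{-2\beta}\le-4(\beta-1)(m-\beta)\rho^{-2\beta}.
\]
By scaling, the same inequality holds for $r$ on $(X,\hat g_s)$. On functions, $\Delta_g+V=g^{ij}(\nabla^2_{\bar g})_{ij}+\partial_s$. So \eqref{eq:geom}, \eqref{eq:r}, and \eqref{eq:decay} give
\[
(\Delta_g+V)\,r^{2-2\beta}\le\Delta_{\hat g_s}r^{2-2\beta}+C\eps r^{-2\beta}\le-r^{-2\beta}.
\]
On the other hand, $(\Delta_g+V)R\ge-C\eps^2r^{-2\beta}$ by \eqref{eq:R} and \eqref{eq:curv}. The maximum principle yields
\begin{equation}\label{eq:Rupper}
0<R\le C\eps^2r^{2-2\beta}.
\end{equation}

\medskip\noindent\textbf{Step 5: The geometry at infinity.}
We now fix $\eps$ and allow constants to depend on it. Let $y_0$ be a minimum point of $b$, and let $o=(0,y_0)$. The point $y_0$ is fixed by every $\Psi_s$. Moving first along $\IR\times\{y_0\}$ and then inside a slice, we see that $|xo|\le C(|s|+r)$. Since $s$ and $r$ are Lipschitz,
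\[
C^{-1}(|s|+r)\le1+|xo|\le C(|s|+r).
\]
Moreover, $\eps|s|\le\lambda^\beta\le r^\beta$, so $1+|xo|\le Cr^\beta$. Parts (b) and (c) now follow from \eqref{eq:curv} and \eqref{eq:Rupper}.

The Sobolev inequality for $g$ gives the lower volume bound in (a). The upper bound holds because each slice of $\{r\le S\}$ has volume at most $CS^{n-1}$.

The Sobolev inequality and $R>0$ also bound Perelman's entropy $\mu(g,\tau)$ from below, uniformly in $\tau>0$. The canonical form has bounded curvature, and its time slices are isometric to $g$. Hence $\mathcal N_{o,0}(\tau)\ge\mu(g,\tau)$ (see \cite[\S5]{Bam20a} and \cite{MZ21}), and the soliton is noncollapsed.

It remains to identify the tangent cone. By \eqref{eq:r}, $|r^2(s,y)-\rho^2(y)|\le C|s|$. Fix $\delta>0$, consider the region $|s|\le S/\delta$, and let $S\to\infty$. Where $\rho(y)\ge\delta S$, we have $r\ge\delta S/2$. So \eqref{eq:geom} and \eqref{eq:decay} give $g=(1+o(1))(ds^2+g_\CC)$ there. The slices of the remaining tube $\{\rho(y)\le\delta S\}$ have diameter at most $C\delta S$, and $|\nabla s|_g\to1$ at infinity. Hence a path through the tube can shorten distances by at most $C\delta S+o(S)$. Letting $S\to\infty$ and then $\delta\to0$, we conclude that $(M,S^{-2}g,o)$ converges to the metric completion of $\IR\times\CC$.
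\end{proof}

\subsection{Proofs of Proposition \ref{prop:dichotomy} and Corollaries \ref{cor:all} and \ref{cor:cone}}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Write $n=4k+3+j$ with $k\ge8$ and $0\le j\le3$. Take the product of the soliton in Theorem \ref{thm:main} with flat $\IR^j$. This preserves completeness, the Nash entropy, the curvature bound, and Euclidean volume growth. Since $2\beta-2>4k-8\ge n-14$, the last assertion follows from Theorem \ref{thm:main}(c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dichotomy}]
Bamler's theory applies to this class of flows by \cite{Bam21}. Write $\nu_{x,0;t}$ for the conjugate heat kernel measures. We use three facts.
\begin{enumerate}[(i)]
\item A tangent flow at infinity is a metric soliton. If its scalar curvature vanishes on the regular part, then it is a Ricci-flat cone \cite[\S2]{Bam20c}.
\item The rescaled metrics and conjugate heat kernels converge smoothly on the regular part \cite[\S9]{Bam20b}, \cite[Theorem 2.5]{Bam20c}.
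\item Let $\Phi(y)=(4\pi)^{-1/2}\int_{-\infty}^ye^{-z^2/4}dz$. For a Borel set $U$ and $t<0$, the function $x\mapsto\Phi^{-1}(\nu_{x,0;t}(U))$ is $|t|^{-1/2}$-Lipschitz for $g_0$, unless it is identically $\pm\infty$ \cite[Theorem 4.1]{Bam20a}.
\end{enumerate}
Rescale the flow parabolically so that $|x_io|=1$ at time $0$. Then $R(x_i,0)\to0$. Suppose that a subsequence converges to a tangent flow that is not a Ricci-flat cone. By (i), the limit has a regular point with $R>0$ at some time $t<0$. By (ii), there are $c>0$ and open sets $U_i$ such that, for large $i$, we have $R(\cdot,t)\ge c$ on $U_i$ and $\nu_{o,0;t}(U_i)\ge c$. By (iii), $\nu_{x_i,0;t}(U_i)\ge c'>0$. Since $R$ is a nonnegative supersolution of the heat equation,
\[
R(x_i,0)\ge\int_MR(\cdot,t)\,d\nu_{x_i,0;t}\ge cc',
\]
which is a contradiction.

For the last assertion, suppose that no tangent flow at infinity is a Ricci-flat cone. Then the flow is not Ricci flat, so $R(\cdot,0)>0$ by the strong maximum principle. Thus \eqref{eq:quadratic} could fail only along a divergent sequence, and we have just excluded this.
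\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cone}]
Given scales $S_i\to\infty$, choose $x_i\in\{0\}\times X$ with $|x_io|=S_i$. By Theorem \ref{thm:main}(c), $R(x_i)S_i^2\to0$. So Proposition \ref{prop:dichotomy} applies.
\end{proof}

\end{document}
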